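\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\Aa}{\mathrm{Area}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\eps}{\epsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
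\newtheorem{MainTheorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{Disjoint cylinders and the classification of non-arithmetic orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMullen showed that Teichm\"uller curves in $\Hc(2)$ are determined by their discriminant and a spin invariant. We prove a theorem of this kind in every genus. Let $\Mm$ be any $\GL^+(2,\R)$-orbit closure of rank two defined over $\Q$. For all large $D$, we show that the components of the eigenform locus of discriminant $D$ in $\Mm$ correspond bijectively to the monodromy orbits of real multiplications, taken modulo an integer independent of $D$. By the finiteness theorem of Eskin, Filip and Wright, this accounts for all but finitely many non-arithmetic orbit closures in each stratum.

It follows that the number of non-arithmetic Teichm\"uller curves of discriminant $D$ in a stratum is a bounded and eventually periodic function of $D$, and that these curves are defined over number fields of bounded degree. The proof uses one pair of disjoint families of cylinders. It requires no list of the cylinder diagrams of $\Mm$.
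\end{abstract}

\maketitle

\section{Introduction}

\subsection{Orbit closures and eigenforms}
By the work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, a $\GL^+(2,\R)$-orbit closure of translation surfaces is locally defined by real linear equations in period coordinates. Its {\em rank} is half the dimension of the image of its tangent space in absolute cohomology. Its {\em degree} is the degree of the number field over which the equations are defined \cite{Wri14}, and it is {\em arithmetic} if the degree is one. Closed orbits project to {\em Teichm\"uller curves}. Such a curve is non-arithmetic exactly when it is not generated by a square-tiled surface.

Calta \cite{Cal} and McMullen \cite{McM03,McM07} found infinitely many non-arithmetic orbit closures in genus two. They are the loci of eigenforms for real multiplication in $\Hc(2)$ and $\Hc(1,1)$. The same construction applies inside every arithmetic orbit closure of rank two, for instance the Prym loci \cite{McM06} and the gothic locus \cite{MMW} (see also \cite{EMMW}). There is no other source of infinite families.

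\begin{Theorem}[Eskin--Filip--Wright {\cite[Theorem 1.5]{EFW}}]\label{thm:EFW}
In each genus, all but finitely many orbit closures have rank one and degree at most two. There are finitely many arithmetic orbit closures of rank two such that all but finitely many orbit closures of rank one and degree two have codimension two in one of them.
\end{Theorem}

This theorem locates the infinite families, but it does not say what their members are. An eigenform locus may be disconnected, and each of its components is a different orbit closure.

\subsection{Prototypes and the cylinder graph}
In $\Hc(2)$ the components were determined by McMullen \cite{McM05}, after work of Hubert and Leli\`evre \cite{HL} on square-tiled surfaces. He encoded two-cylinder decompositions by integer {\em prototypes} and joined these by {\em butterfly moves}. Lanneau and Nguyen carried out the same program for the Prym loci in genus three and for the Prym locus in $\Hc(6)$ \cite{LN14,LN18,LN20}. Each of these proofs starts from an explicit description of the cylinder decompositions in the locus. For the gothic locus, M\"oller and Torres-Teigell \cite{MT} computed the Euler characteristics of the eigenform loci. We know of no earlier result that bounds the number of components, independently of the discriminant, in arbitrary genus.

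Our starting point is Nguyen's study \cite{Ng} of the subgraph of the curve graph spanned by the cylinders of a surface of genus two. He observed that in $\Hc(2)$ a butterfly move is an edge of this graph, that is, a pair of disjoint cylinders in different directions. Such pairs exist in every orbit closure of rank two. We will see that a single one of them is enough to classify the components.

\subsection{Statement of results}
Let $\Mm$ be an arithmetic orbit closure of rank two. Let $H$ be the quotient of $H_1(X,\Z)$ by the classes whose periods vanish identically on $\Mm$ near $(X,\omega)$. It is a lattice of rank four with a rational symplectic form, and integration of $\omega$ gives a map $\phi:H\to\C$. Let $G\subset\Sp(H)$ be the monodromy group of $\Mm$, and set
$$
\V=\{\text{self-adjoint endomorphisms of }H\}/\Z\cdot\mathrm{Id}\simeq\Z^5 .
$$
A self-adjoint endomorphism of $H$ satisfies a quadratic equation, whose discriminant defines a quadratic form $\disc$ on $\V$. For $D>0$ let $\V_D$ be the set of primitive vectors of discriminant $D$. A surface in $\Mm$ is an {\em eigenform of discriminant $D$} if $\phi$ is an eigenvector of some $v\in\V_D$ for its larger eigenvalue. The vector $v$ is then unique. We write $\Mm_D$ for the set of these surfaces. Each component of $\Mm_D$ determines a $G$-orbit in $\V_D$.

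\begin{MainTheorem}\label{MThm:A}
Let $\Mm$ be an arithmetic orbit closure of rank two, in any stratum. There are integers $Q$ and $D_0$ such that, for every $D\geq D_0$, reduction of $v$ modulo $Q$ gives a bijection
$$
\pi_0(\Mm_D)\longrightarrow G\backslash\big(\text{image of $\V_D$ in }\V/Q\V\big).
$$
For $D\geq D_0$ the set on the right depends only on the residue of $D$ modulo a fixed integer.
\end{MainTheorem}

In $\Hc(2)$ one may take $Q=2$, and the invariant is McMullen's spin. When $\dim\Mm=4$ the components of $\Mm_D$ are closed orbits. The theorem also allows $\dim\Mm>4$, so it covers the Prym eigenform loci in all strata.

The {\em discriminant} of an orbit closure of rank one and degree two is the discriminant of the order of real numbers that preserve the group of absolute periods.

\begin{MainTheorem}\label{MThm:B}
Fix a stratum. For non-square $D$, let $N(D)$ be the number of orbit closures of rank one, degree two and discriminant $D$ in this stratum, and let $N_0(D)$ be the number of closed orbits among them. Then $N$ and $N_0$ are bounded, and for large $D$ they agree with periodic functions of $D$.
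\end{MainTheorem}

By Theorem~\ref{thm:EFW}, only finitely many non-arithmetic orbit closures escape this count. Here is an arithmetic consequence.

\begin{MainTheorem}\label{MThm:C}
Every non-arithmetic Teichm\"uller curve generated by an Abelian differential of genus $g$ is defined, as a subvariety of the moduli space, over a number field of degree bounded in terms of $g$.
\end{MainTheorem}

The threshold $D_0$ is not effective, because we use \cite{EMM}. We do not determine the finite lists in Theorem~\ref{thm:EFW}. Theorem~\ref{MThm:A} includes square discriminants, but the general classification of orbits of square-tiled surfaces (see \cite{Dur,JM}) is a different problem, which we do not address.

\subsection{Outline}
Section~\ref{sec:prelim} collects background and shows that components of large discriminant meet any given open set. In Section~\ref{sec:stair} we build a family of surfaces from two disjoint families of cylinders, and we extend McMullen's butterfly move to it. Section~\ref{sec:finite} shows, by a volume estimate, that the cylinder decompositions arising in this family are of finitely many types. We have no formula for the type, and it need not be determined by congruences. In Section~\ref{sec:gcd} we remove common divisors from the coordinates. In Section~\ref{sec:connect} we show that the type has no influence on the component. The theorems are proved in Section~\ref{sec:proofs}.

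\section{Preliminaries}\label{sec:prelim}

An orbit closure is properly immersed in its stratum. From now on $\Mm$ denotes the source of this immersion. A point of $\Mm$ is thus a surface $(X,\omega)$, with set of zeros $\Sigma$, together with the real tangent space $T\subset H^1(X,\Sigma;\R)$ of a branch. Let $p$ be the projection to absolute cohomology, and put $\Kc=T\cap\ker p$. The space $p(T)$ is symplectic \cite{AEM} and dual to $H\otimes\R$. We write $\langle\cdot,\cdot\rangle$ for the induced form on $H$, and $\wedge$ for the determinant on $\C=\R^2$.

\subsection{Cylinders}
For a cylinder with core curve $\gamma$, let $\gamma^*\in H^1(X,\Sigma;\Z)$ be the intersection number with $\gamma$. Parallel cylinders are always oriented consistently. By Poincar\'e duality,
\begin{equation}\label{eq:dual}
\text{if }\ \sum\xi_i\gamma_i^*\in T,\ \text{ then it induces the functional }\ \Big\langle\sum\xi_i\gamma_i,\cdot\Big\rangle\ \text{ on }H.
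\end{equation}
A {\em class} is a maximal set of cylinders whose cores are proportional in $H$. We use two results of Wright \cite[Theorems 5.1 and 1.10]{Wri15}.
\begin{itemize}
\item[(W1)] If the cylinders of a class have heights $h_i$, then $\sum h_i\gamma_i^*\in T$. Stretching and shearing them simultaneously keeps the surface in $\Mm$.
\item[(W2)] Some surface in $\Mm$ has two horizontal cylinders whose cores are independent in $H$.
\end{itemize}
A closed geodesic crosses parallel cylinders always with the same sign. So \eqref{eq:dual} gives the following.

\begin{Lemma}\label{lm:disjoint}
Consider cylinders whose cores are proportional to $c\in H$, such that a positive combination of the $\gamma_i^*$ lies in $T$. A closed geodesic $\gamma$ with $\langle c,\gamma\rangle=0$ crosses none of them.
\end{Lemma}

\subsection{Eigenforms}
For any surface in $\Mm$, the formula $\langle v_\phi a,b\rangle=\phi(a)\wedge\phi(b)$ defines a self-adjoint operator $v_\phi$ on $H\otimes\R$, with eigenvalues $0$ and $\Aa(X,\omega)$. The surface lies in $\Mm_D$ if and only if $v_\phi$ represents an element of $\V_D$ once the area is scaled to $\sqrt D$.

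Call two points of $\Mm$ {\em equivalent} if they are joined by a path along which $v_\phi$ is constant up to a positive factor. Paths in a $\GL^+(2,\R)$-orbit have this property, and so do paths with constant absolute periods. By \cite{Fil16}, $p(T)$ is a Hodge substructure. The vector $v$ of an eigenform is then a Hodge class, and Hodge classes of given discriminant are locally finite. Hence $\Mm_D$ is closed, and its components are equivalence classes. They are orbit closures of rank one whose tangent spaces contain $\Kc$.

\begin{Lemma}\label{lm:dense}
Let $\hat\Mm\to\Mm$ be a finite connected cover and let $\Omega\subset\hat\Mm$ be open and nonempty. All but finitely many components of the preimages of the loci $\Mm_D$, $D>0$, meet $\Omega$.
\end{Lemma}
\begin{proof}
A closed invariant subset of a stratum is a finite union of orbit closures \cite[Theorem 2.2]{EMM}. So a closed invariant nowhere dense subset of $\hat\Mm$ lies over finitely many proper suborbit closures. It has real codimension at least two and does not separate $\hat\Mm$.

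Let $F$ be the closure of the union of the components that miss $\Omega$. Applying the remark to the boundary of $F$, we see that $F$ has empty interior. Hence $F$ lies over finitely many proper suborbit closures. If one of them contains an open piece of a component, its tangent space contains $\Kc$. It then has rank one, so it has the same dimension as the component. Only finitely many components can occur.
\end{proof}

For integers $a\neq0$ and $m\ge1$, let $a_m$ be the largest positive divisor of $a$ all of whose prime factors divide $m$.

\begin{Lemma}\label{lm:val}
Let $P$ be a product of nonzero integral linear forms on $\V$, and let $m\geq1$. There is a power $r$ of $m$ such that every primitive $v\in\V$ has a translate $\psi v$, $\psi\in G$, with $P(\psi v)\neq0$ and $P(\psi v)_m\mid r$.
\end{Lemma}
\begin{proof}
The group $G$ is Zariski dense in the symplectic group \cite[Corollary 1.7]{Fil17}, which is connected and acts absolutely irreducibly on $\V\otimes\Q$. Given primitive vectors $v_\ell\in\V\otimes\Z_\ell$ for the primes $\ell\mid m$, we can therefore find $\psi\in G$ with all $P(\psi v_\ell)\neq0$. The valuations of these numbers are locally constant in $(v_\ell)$, and the set of tuples $(v_\ell)$ is compact.
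\end{proof}

\section{Staircases}\label{sec:stair}

\subsection{Construction}
Let $c,c'\in H$ be the cores given by (W2). By (W1) and \eqref{eq:dual} we have $\langle c,c'\rangle=0$. Cylinders persist under small deformations, and the number of parallel cylinders is bounded. So there is a nearby open set $\mathcal O\subset\Mm$ on which
\begin{itemize}
\item $\phi(c)\wedge\phi(c')>0$,
\item the classes $\Cb$ and $\Cb'$ determined by $c$ and $c'$ neither gain nor lose cylinders,
\item the saddle connections bounding these cylinders stay parallel to their cores.
\end{itemize}
The two classes are disjoint by Lemma~\ref{lm:disjoint}. Fix $(X_0,\omega_0)\in\mathcal O$ with rational periods, and let $Z$ be the complement of $\Cb\cup\Cb'$. It has positive area, because the closures of $\Cb$ and $\Cb'$ meet in a finite set.

Apply three matrices of $\GL^+(2,\R)$ to $Z$, $\Cb$ and $\Cb'$. We require the first two to agree in the direction of $c$, and the first and third to agree in the direction of $c'$. The pieces then glue to a surface, which lies in $\Mm$ by (W1). We call it a {\em staircase}. A triangulation of $X_0$ compatible with the three pieces gives a triangulation of every staircase.

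Let $\sigma,\sigma'\in T$ be the vectors that (W1) attaches to $\Cb,\Cb'$. The periods of staircases lie in $V\otimes\C$, where
$$
V=\mathrm{span}(\re\omega_0,\im\omega_0,\sigma,\sigma').
$$
The space $V$ is rational, and $p:V\to p(T)$ is an isomorphism. So each relative cycle defines an element of $H\otimes\Q$, with bounded denominator, which computes its period on all staircases.

\begin{Lemma}\label{lm:basis}
After multiplying $c$ by a positive rational number, there is a symplectic basis $(c,\delta,c',\delta')$ of $H\otimes\Q$ such that on every staircase
$$
\Aa(\Cb)=\phi(c)\wedge\phi(\delta),\qquad \Aa(Z)=\phi(c)\wedge\phi(c'),\qquad \Aa(\Cb')=\phi(c')\wedge\phi(\delta'+c).
$$
Every $\phi$ that makes these three numbers positive is the period map of a unique staircase $X(\phi)$.
\end{Lemma}
\begin{proof}
Write the cores of $\Cb$ as $\lambda_ic$, choose a positively oriented saddle connection $s_i$ across each cylinder, and put $\delta=\sum\lambda_is_i$. This gives the first formula. Evaluating $\sigma$ and $\sigma'$ on $\delta$ and using \eqref{eq:dual}, we get $\langle c,\delta\rangle=1$ and $\langle c',\delta\rangle=0$. Define $\delta''$ in the same way from $\Cb'$, and let $\kappa=\langle\delta'',\delta\rangle$. Then $\delta'=\delta''-\kappa c$ completes a symplectic basis. Computing the total area in this basis gives $\Aa(Z)=\kappa\,\phi(c)\wedge\phi(c')$. So $\kappa>0$, and rescaling $c$ makes $\kappa=1$. The three pairs of periods in the statement determine the three matrices.
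\end{proof}

\subsection{Coordinates and the butterfly move}
Put $A_1=\phi(c)\wedge\phi(\delta)$ and $A_2=\phi(c')\wedge\phi(\delta')$. We describe $v=v_\phi$ by the pair $(e,B)$, where
$$
e=A_1-A_2,\qquad B=\begin{pmatrix}x&y\\u&z\end{pmatrix}=\begin{pmatrix}\phi(c)\wedge\phi(c')&\phi(c)\wedge\phi(\delta')\\ \phi(\delta)\wedge\phi(c')&\phi(\delta)\wedge\phi(\delta')\end{pmatrix}.
$$
These are rational linear coordinates on $\V\otimes\R$. The Pl\"ucker relation reads $A_1A_2=\det B$, so
$$
D=\disc(v)=e^2+4\det B,\qquad A_1=\tfrac12(\sqrt D+e),\qquad A_2=\tfrac12(\sqrt D-e).
$$
Suppose that $x>0$ and $-\sqrt D<e<\sqrt D-2x$. By Lemma~\ref{lm:basis}, $v$ then determines a staircase up to $\SL(2,\R)$. We denote its equivalence class by $[v]=[e,B]$.

To avoid denominators we multiply all vectors of $\V$ by a fixed positive integer. This multiplies all discriminants by a fixed square. We may then assume that $\V\subset\Z^5$.

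Exchanging the roles of $\Cb$ and $\Cb'$ replaces our basis by $(c',\delta'+c,-c,-\delta-c')$. The coordinates of the same surface become
\begin{equation}\label{eq:star}
v^*=(e^*,B^*),\qquad e^*=-e-2x,\qquad B^*=\begin{pmatrix}x&u\\y&z-e-x\end{pmatrix}.
\end{equation}
This involution is our version of the butterfly move of \cite{McM05}. Every statement below has a {\em mirror version}, in which $v^*$ plays the role of $v$. All constants are chosen to serve for both versions.

\subsection{The direction of $\Cb$}\label{sec:horizontal}
Let $\SL_2^+$ be the set of $R\in\SL(2,\Z)$ with $R_{21}>0$. For such an $R$, define $d,f$ by $(c',\delta')=(d,f)R$. Let $X_R(w,h,t)$ be the staircase with
$$
\phi(c)=w_1,\qquad\phi(d)=w_2,\qquad\phi(\delta)=t_1+ih_1,\qquad\phi(f)=t_2+ih_2 .
$$
It exists whenever $w_1,h_1,h_2>0$ and $w_2>R_{21}w_1$. Its horizontal foliation is determined by the imaginary parts of the edges of the triangulation. These are fixed rational multiples of $h_1$ in $\Cb$, and of $h_2$ elsewhere. So the surface is horizontally periodic, and its cylinder diagram depends only on $R$.

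The cylinders of $\Cb$ have heights $\eta_ih_1$, where $\eta_i$ does not depend on $R$. The other horizontal cylinders have heights $\theta_ih_2$, and their cores lie in the span of $c$ and $d$. None of these cores is proportional to $c$. Otherwise the cylinder would lie in $Z$ by Lemma~\ref{lm:disjoint}, and it would belong to $\Cb$ on $X_0$. We may therefore write these cores as $\lambda_i(d+\nu_ic)$, and letting $w_1\to0$ shows that $\lambda_i>0$. Since $\im\phi=\langle h_1c+h_2d,\cdot\rangle$, formula \eqref{eq:dual} gives
\begin{equation}\label{eq:sum}
\sum_{i\notin\Cb}\theta_i\lambda_i=1,\qquad\sum_{i\notin\Cb}\theta_i\lambda_i\nu_i=0 .
\end{equation}

\subsection{Elementary moves}
Put $U=\mat1101$ and $L=\mat1011$. For a constant $\alpha\in(0,1/10)$, fixed in the next lemma, we call $v$ {\em thin} if
$$
|e|\leq\tfrac12\sqrt D\qquad\text{and}\qquad0<x\leq\alpha\sqrt D .
$$

\begin{Lemma}\label{lm:moves}
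There are $\alpha$ and an integer $m\ge1$ such that, for every thin $v=(e,B)$ and every $a\in m\Z$:
\begin{itemize}
\item[(i)] $[e,L^aB]=[e,B]=[e,BU^a]$;
\item[(ii)] if $|y|\leq\alpha\sqrt D$ and $(e,BL^a)$ is thin, then $[e,BL^a]=[e,B]$.
\end{itemize}
\end{Lemma}
\begin{proof}
The changes in (i) shear $\Cb$ or $\Cb'$. Each cylinder is twisted by a fixed rational multiple of $a$ turns, which is an integer for suitable $m$.

For (ii) take $R=\mat0{-1}10$, so that $d=-\delta'$ and $f=c'$. Let $E_i$ be the horizontal cylinders of $X_R$ outside $\Cb$, with cores $\gamma_i$. We claim that for small $\alpha$ they are present on every thin staircase with $|y|\le\alpha\sqrt D$.

Use $\GL^+(2,\R)$ to arrange $\phi(d)=1$ and $\phi(f)=i$. Then $\phi(c)=(x+iy)/A_2=O(\alpha)$, and the edges outside $\Cb$ are affine functions of $\phi(c)$. When $\phi(c)$ is real, the middle curve of $E_i$ crosses a fixed cyclic sequence of triangles, and it stays at distance at least $\theta_i/2$ from their developed vertices. In general the vertices over one period, and the period vector itself, move by $O(\alpha)$. So a line parallel to the new period vector still separates the upper vertices from the lower ones. It projects to a closed geodesic, which proves the claim. The $E_i$ remain disjoint from each other and from $\Cb$, since their geometric intersection numbers vanish.

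Let $\phi_s$ be obtained from $\phi$ by adding $s\phi(\delta')$ to $\phi(c')$. Its coordinates are $(e,BL^s)$, so the claim applies for all $s$ between $0$ and $a$. On $X(\phi_s)$, twist each $E_i$ by $s\theta_i/\lambda_i$ turns. This adds
$$
s\sum\theta_i\,\phi(d+\nu_ic)\,\gamma_i^*
$$
to the periods. The number $\nu_i$ is constant on each class, so this vector lies in $T\otimes\C$ by (W1) applied to $X_R$. We therefore stay in $\Mm$. By \eqref{eq:dual} and \eqref{eq:sum}, the absolute periods change by
$$
s\,\phi(d)\langle d,\cdot\rangle+s\Big(\sum\theta_i\lambda_i\nu_i^2\Big)\phi(c)\langle c,\cdot\rangle .
$$
The first term takes $\phi_s$ back to $\phi$. We cancel the second by shearing $\Cb$. This produces a path with constant absolute periods that starts at $X(\phi)$. For suitable $m$, all the twists at $s=a$ are by whole turns, so the path ends at $X(\phi_a)$.
\end{proof}

We enlarge $m$ so that it is even and $m\Z^5\subset\V$. The greatest common divisor of the coordinates of a primitive vector of $\V$ then divides $m$.

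\section{Finitely many types of cylinder decompositions}\label{sec:finite}

The main geometric input is the following.

\begin{Proposition}\label{prop:color}
The set $\SL_2^+$ can be partitioned into finitely many {\em types} with the following property. Let $B_0=\mat0k{*}{*}$ with $k>0$, and let $R,\tilde R$ have the same type. If $(e,B_0R)$ and $(e,B_0\tilde R)$ are thin, then $[e,B_0R]=[e,B_0\tilde R]$.
\end{Proposition}

The two staircases in the statement are $X_R(w,h,t)$ and $X_{\tilde R}(w,h,t)$ with the same parameters. We may take $w_1=1$, and then $h_1=A_1\geq k=h_2$. We will join them by a path with constant absolute periods.

We use the following construction. Take a cylinder diagram, and a complex relative cohomology class that has positive real part on every horizontal saddle connection. The two boundaries of each cylinder develop to periodic piecewise linear graphs over the real axis. If the top graph always lies above the bottom one, the regions between them glue to a translation surface with the given periods. We call it a {\em zigzag surface}. A path of zigzag surfaces that starts in $\Mm$ and has periods in $T\otimes\C$ stays in $\Mm$.

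\subsection{Moving the zeros apart}
There is an integer $m_0$, independent of $R$, such that all relative cycles have coordinates in $\frac1{m_0}\Z$ in the basis $(c,\delta,d,f)$. An element of $\Kc$ is a function on $\Sigma$ modulo constants. Fix a small rational $\rho\in\Kc$ which takes equal values at two zeros only if every element of $\Kc$ does. (If $\Kc=0$, then $\rho=0$.) For $h_1\geq h_2$, let $X'_R(w,h,t)$ be the zigzag surface obtained by adding $ih_2\rho$ to the periods of $X_R(w,h,t)$. It is joined to $X_R(w,h,t)$ by a path with constant absolute periods.

For $h_1=h_2=1$ the imaginary periods are rational, so $X'_R$ is horizontally periodic. Changing $w$ or $t$ does not alter the horizontal foliation, and changing $h_1$ only alters the heights of $\Cb$. So all the $X'_R(w,h,t)$ have the same diagram $\Dc_R$. Their vector of heights has the form $h_1\eta+h_2\theta'$, where $\eta$ is supported on $\Cb$. Let $\Tw\subset T$ be the space of vectors that vanish on the horizontal saddle connections. We write its elements in the basis $(\gamma_i^*)$.

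\begin{Lemma}\label{lm:bounded}
The cylinders of $\Dc_R$ outside $\Cb$ have cores $\lambda_i(d+\nu_ic)$ with $\lambda_i>0$. The space $\Tw$ is the annihilator of $c$ and $d$ in $T$. As $R$ varies, the data $(\Dc_R,\eta,\theta',(\lambda_i),\Tw)$ take finitely many values.
\end{Lemma}
\begin{proof}
Choose $t_2$ so that $\phi(c')$ is vertical. Then $ih_2\rho=\phi(c')\rho/R_{21}$, and both $\Cb$ and $\Cb'$ persist on $X'_R$. Their complement is a linear image of the corresponding complement in the surface with periods $\omega_0+\omega_0(c')\rho/R_{21}$. That surface lies in $\mathcal O$ because $\rho$ is small. By Lemma~\ref{lm:disjoint} and the choice of $\mathcal O$, no cylinder outside $\Cb$ has core proportional to $c$. The first assertion follows as in Section~\ref{sec:horizontal}, and so does the relation $\sum_{i\notin\Cb}\theta'_i\lambda_i=1$. The positive numbers $\theta'_i,\lambda_i$ in this sum have bounded denominators, so they take finitely many values. On $\Cb$ we have $\theta'_i=\rho(s_i)$.

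Take $h_1=h_2=1$. If $s$ is a horizontal saddle connection of $X'_R$, then $\rho(s)\in\frac1{m_0}\Z$, and so $\rho(s)=0$. Hence $\Kc\subset\Tw$. The vectors $\eta,\theta'\in\Tw$ induce $\langle c,\cdot\rangle$ and $\langle d,\cdot\rangle$ on $H$. So $\Tw$ is spanned by $\Kc,\eta,\theta'$, and it is the annihilator of $c$ and $d$. Finally, there are finitely many diagrams with labelled zeros, and such a diagram determines the position of $\Kc$.
\end{proof}

\subsection{A volume estimate}
Lemma~\ref{lm:bounded} does not bound the coefficients of the equations of $\Mm$ in these coordinates. For this we use the finiteness of volume.

\begin{Lemma}\label{lm:volume}
Fix the data in Lemma~\ref{lm:bounded}. Up to Dehn twists in the cylinders, only finitely many subspaces $T$ of the cohomology of the diagram occur.
\end{Lemma}
\begin{proof}
Let $\mu$ be the Lebesgue measure on $\Mm$, normalized by the lattice of integral classes in $T$. By the Siegel--Veech formula \cite{Vee,EMa}, the surfaces with area in a fixed compact subinterval of $(0,\infty)$ and a saddle connection of length $O(\eps)$ have measure $O(\eps^2)$. We show that each $T$ accounts for a definite part of this measure. Implied constants do not depend on $T$ unless we indicate otherwise.

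Fix a cylinder outside $\Cb$, with core $\gamma_0$. On $T$, each horizontal saddle connection equals $ac+b\gamma_0$, where either $b>0$, or $b=0$ and $a>0$. Choose $\xi_0,\xi_1\in T$ dual to $(\gamma_0,c)$. Write $\Tw=\Tw_1\oplus\Tw_2$, where $\Tw_1$ consists of all vectors of $\Tw$ supported on $\Cb$. Let $\Delta_j\subset\Tw_j$ be small balls about $0$, independent of $T$. Consider the classes $w\xi_0+\zeta\xi_1+\tau$ with
\begin{gather*}
w\in[1,2],\qquad\zeta\in\eps\,([1,2]+i[1,2]),\\
\re\tau\in\eps\Delta_1+\Delta_2,\qquad\im\tau\in\eps^{-1}(\eta+\Delta_1)+\theta'+\Delta_2 .
\end{gather*}
Let $\eps$ be small in terms of $T$. The horizontal saddle connections then have positive real part and imaginary part $O_T(\eps)$. The heights differ from $\im\tau$ by $O_T(\eps)$. So these classes define zigzag surfaces. They lie in $\Mm$, as one sees by letting $\im\zeta$ decrease to $0$.

The areas of these surfaces are bounded above and below, and each has a saddle connection of length $O(\eps)$. Each region between two graphs contains a flat cylinder whose modulus is bounded below. Rotating through angles in $[0,1]$, we obtain a set of parameters of measure $\gg\eps^2$. Indeed, the volume of the set of $\tau$ does not depend on $\eps$ or $T$. Also the integral classes of $T$ map, under evaluation on $(\gamma_0,c)$, to a lattice of bounded covolume.

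We claim that almost every surface $Y$ arises a bounded number of times, even when $T$ ranges over an arbitrary finite set of inequivalent subspaces. Cylinders of modulus bounded below have bounded pairwise intersection numbers, so $Y$ has boundedly many of them. There are thus boundedly many ways to choose and label the cylinders of the diagram. Such a choice determines the rotation, since $\gamma_0$ must be horizontal. It also determines the zigzags, whose vertices are the zeros met by vertical segments running from one core to the next. So it determines the marking, up to Dehn twists and boundedly many choices. For almost every $Y$ there is only one branch of the orbit closure, and this determines $T$.

It remains to see that two of our classes cannot differ by a nontrivial product of Dehn twists. As $\Delta_2$ is small, the twists outside $\Cb$ would be trivial. The $\Tw_2$-components of $\tau$ would then agree. As $\Delta_1$ is small, the twists in $\Cb$ would be trivial too. This proves the claim.

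Hence $n$ inequivalent subspaces give $n\eps^2\ll\eps^2$ for all small $\eps$, and $n$ is bounded.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:color}}
\begin{proof}
Consider the matrices $R$ that give the same data in Lemma~\ref{lm:bounded} and the same subspace $T$, and identify their diagrams accordingly. Each provides a symplectic basis $(c,\delta,d,f)$ of the dual of $p(T)$. The vectors $c$ and $d$ are the same for all of them, being dual to $\eta$ and $\theta'$. So two such bases are related by
$$
\tilde\delta=\delta+n_{11}c+n_{12}d,\qquad\tilde f=f+n_{12}c+n_{22}d,
$$
where the symmetric matrix $(n_{ij})$ is rational with bounded denominator.

Let $\mathcal N$ be the group of symmetric matrices induced by multitwists that preserve $T$. Apply (W1) to a surface with rational heights. It shows that each class of horizontal cylinders supports such a multitwist, acting as a nontrivial transvection along the core. If there are at least three classes, then $\mathcal N$ has rank three.

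Suppose there are only two classes. By \eqref{eq:sum} their cores are proportional to $c$ and $d$, so $\mathcal N$ contains a lattice of diagonal matrices. For $\sum\xi_i\gamma_i^*\in\Kc$, formula \eqref{eq:dual} gives $\sum_{i\in\Cb}\lambda_i\xi_i=0$. So the functional $\sum_{i\in\Cb}\lambda_is_i$ on $T$ factors through $p$. Another choice of the $s_i$ changes it by a multiple of $c$. By the definition of $\delta$ we get $\tilde\delta-\delta\in\Q c$, that is, $n_{12}=0$.

In both cases the matrices $(n_{ij})$ lie in finitely many cosets of $\mathcal N$. We define the type of $R$ to consist of the data in Lemma~\ref{lm:bounded}, the subspace $T$, and this coset.

If $R$ and $\tilde R$ have the same type, we can identify the diagrams so that the subspaces and the bases agree. Then $X'_R(w,h,t)$ and $X'_{\tilde R}(w,h,t)$ have the same absolute periods. The horizontally periodic surfaces with this diagram form a convex set in $T\otimes\C$. The segment between our two surfaces is the required path.
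\end{proof}

\section{Reducing common divisors}\label{sec:gcd}

From now on all vectors are integral. Write $k=\gcd(x,y)$ and $k^*=\gcd(x,u)$. Let $\ct(B)$ be the greatest common divisor of the entries of $B$. The next statement plays the role of McMullen's passage to reduced prototypes.

\begin{Proposition}\label{prop:gcd}
Let $q\geq m$ be a power of $m$, and let $Q$ be a multiple of $q$. There is $\eps>0$ such that the following holds for large $D$. For every $v\in\V_D$ with $|e|\le\eps\sqrt D$ and $0<x\leq\eps\sqrt D$, there is a thin vector $v^\sharp$ of discriminant $D$ such that
\begin{itemize}
\item $[v^\sharp]=[v]$ and $|e^\sharp|\leq\sqrt D/5$,
\item every prime factor of $\gcd(x^\sharp,y^\sharp)$ divides $m$,
\item $v^\sharp\equiv v\bmod q$, and $v^\sharp\bmod Q$ depends only on $v\bmod Q$.
\end{itemize}
\end{Proposition}
\begin{proof}
Implied constants may depend on $Q$. Write $B=B_0R$, where $R\in\SL_2^+$ has second row $(x,y)/k$. Replace $R$ by a matrix of the same type and the same residue modulo $Q$, taken from a fixed finite set. Then multiply on the right by a bounded power of $U^Q$. By Proposition~\ref{prop:color} and Lemma~\ref{lm:moves}(i) we can arrange
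$$
0<x\ll k,\qquad 0<y\ll k,
$$
without changing $[v]$, $e$, $k$, $\ct(B)$ or $v\bmod Q$. We call this {\em shortening}.

All our moves are unimodular, so the common divisor of the five coordinates always divides $m$. By \eqref{eq:star},
\begin{equation}\label{eq:ct}
\ct(B)\mid k^*,\qquad\ct(B^*)\mid k^*,\qquad\gcd(\ct(B),\ct(B^*))\mid m .
\end{equation}

\noindent{\em Step 1: making $k$ small.} Shorten, and compare the values of $k^*$ for $B$ and for $BL^Q$. They divide $x$ and $x+Qy$ respectively, so their least common multiple is $\ll k$. Their greatest common divisor divides $Q\,\ct(B)$. By Lemma~\ref{lm:moves}(ii) we may therefore assume that $k^*\ll\sqrt{k\,\ct(B)}$. Now apply the mirror version of this operation. By \eqref{eq:ct}, the new value of $k$ is
$$
\ll\sqrt{k^*\,\ct(B^*)}\ll\frac{k^*}{\sqrt{\ct(B)}}\ll\sqrt k\leq D^{1/4}.
$$
Throughout this step $x$, $e$ and the shortened entries are $O(\eps\sqrt D)$. So the moves are allowed if $\eps$ is small.

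\medskip
\noindent{\em Step 2: removing the remaining primes.} Shorten again. We look for $a\geq0$, divisible by $q$, such that the first column $(x+ay,u+az)$ of $BL^a$ is nonzero modulo every prime $\ell\nmid m\,\ct(B)$. This excludes at most one residue of $a$ for each $\ell\mid\det B$, and none for the other primes.

Choose $a\bmod Q$ by a rule that depends only on $v\bmod Q$, so as to satisfy the conditions at the primes dividing $Q$. The number $\det B$ lies in $(0,D)$, so it has $j=o(\log D)$ prime factors. By inclusion and exclusion, any $4^j+1$ consecutive terms of our progression contain a suitable $a$. So we can take $a=D^{o(1)}$, and Lemma~\ref{lm:moves}(ii) applies.

After this move every prime factor of $k^*$ divides $m\,\ct(B)$. By \eqref{eq:ct}, every prime factor of $\ct(B^*)$ divides $m$. Also $k^*\leq D^{1/4+o(1)}$. The mirror version of the same operation now gives a vector in which every prime factor of $k$ divides $m$. Step 2 changes $e$ by at most $D^{1/4+o(1)}$.
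\end{proof}

\section{Connecting staircases}\label{sec:connect}

Let $r$ be given by Lemma~\ref{lm:val} for $P=xyu$, and put $q=m^3r^2$.

\begin{Proposition}\label{prop:connect}
There is a multiple $Q_1$ of $q$ such that the following holds for large $D$. Let $v^0$ have discriminant $D$, with $x^0y^0u^0\ne0$ and $(x^0y^0u^0)_m\mid r$. Let $v,\tilde v$ be thin vectors of discriminant $D$, congruent to $v^0$ modulo $q$. Suppose that all prime factors of $\gcd(x,y)$ and $\gcd(\tilde x,\tilde y)$ divide $m$, and that
$$
|e|,|\tilde e|\leq\sqrt D/5,\qquad e\equiv\tilde e\bmod Q_1 .
$$
Then $[v]=[\tilde v]$.
\end{Proposition}

There are finitely many residues $v^0\bmod q$, so we may fix one. Put $\xi=(x^0)_m$ and $n(e)=(D-e^2)/4$. Below, $e$ ranges over integers congruent to $e^0$ modulo $q$.

\subsection{A finite set of states}
Call a pair $(x,y)$ {\em admissible} if $x>0$, $(x,y)\equiv(x^0,y^0)\bmod q$, and all prime factors of $k=\gcd(x,y)$ divide $m$. Then $x_m=\xi$, and $k$ is a fixed divisor of $r$. Given $e$ and an admissible pair, choose $u$ with
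\begin{equation}\label{eq:u}
u\equiv u^0\bmod q,\qquad yu\equiv-n(e)\bmod x/\xi .
\end{equation}
We have $n(e)+yu\equiv x^0z^0\bmod q/4$. So $z=(n(e)+yu)/x$ is an integer, congruent to $z^0$ modulo $mr$. Thus there is a matrix $B\equiv B^0\bmod mr$ with first row $(x,y)$ and determinant $n(e)$. When $(e,B)$ is thin, put
$$
F(e;x,y)=[e,B].
$$

\begin{Lemma}\label{lm:states}
The class $F(e;x,y)$ does not depend on the choice of $B\equiv B^0\bmod mr$. There are a finite set $S$ of admissible pairs and a map $(x,y)\mapsto s(x,y)\in S$, independent of $e$ and $D$, such that $F(e;x,y)=F(e;s(x,y))$.
\end{Lemma}
\begin{proof}
For each admissible pair fix $R\in\SL_2^+$ with second row $(x,y)/k$. Suppose that two pairs, possibly equal, give matrices $R,\tilde R$ of the same type and the same residue modulo $mr$. Then $BR^{-1}$ and $\tilde B\tilde R^{-1}$ both have first row $(0,k)$ and determinant $n(e)$, and they are congruent modulo $mk$. So they differ by a power of $L^m$ on the left. Lemma~\ref{lm:moves}(i) and Proposition~\ref{prop:color} give $[e,B]=[e,\tilde B]$.
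\end{proof}

Let $F^*$ and $S^*$ be the mirror versions of $F$ and $S$.

\begin{Lemma}\label{lm:primes}
There is a reduced residue class $\mathcal P$ with the following property. For every prime $\ell\in\mathcal P$ and every $s=(x_s,y_s)\in S$, the pair $(\xi\ell,y_s)$ is admissible provided $\ell\nmid y_s$, and if $\ell\leq D^{1/4}$ then $F(e;\xi\ell,y_s)=F(e;s)$. The same holds for $F^*$ and $S^*$. No prime of $\mathcal P$ divides $m$ or any $y_s$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lm:moves}(i) we may add multiples of $qx_s$ to $y_s$. So we may assume that the numbers $y'_s=y_s/(y_s)_m$, for $s\in S\sqcup S^*$, are positive and pairwise coprime. The conditions
$$
\xi\ell\equiv x^0\bmod q,\qquad\xi\ell\equiv x_s\bmod y'_s\quad(s\in S\sqcup S^*)
$$
define a reduced residue class. For $\ell$ in this class, $a=(\xi\ell-x_s)/y_s$ is an integer multiple of $mr$. Apply Lemma~\ref{lm:moves}(ii).
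\end{proof}

Let $\ell\in\mathcal P$ be a prime with $\ell\le D^{1/4}$, and let $y\equiv y^0$ and $u\equiv u^0$ modulo $q$. Reading one staircase in the two ways related by \eqref{eq:star}, we get
\begin{equation}\label{eq:edge}
F(e;\xi\ell,y)=F^*(-e-2\xi\ell;\xi\ell,u)\qquad\text{whenever }\ 4yu\equiv e^2-D\not\equiv0\bmod\ell .
\end{equation}

\subsection{Periodicity in $e$}
Fix $36$ primes of $\mathcal P$ in an interval $(P,2P)$ with $P>5$, and let $\Pi$ be their product. Call an integer $e$ {\em good} if at most $9$ of these primes divide $D-e^2$.

\begin{Lemma}\label{lm:period}
There is a multiple $Q_1$ of $q\Pi$, independent of $D$, such that $F(e+Q_1;s)=F(e;s)$ for all $s\in S$ and all good $e$ with $|e|\leq\sqrt D/3$. The same holds for $F^*$.
\end{Lemma}
\begin{proof}
Let $e$ be good. The $36$ numbers $-e-2\xi\ell$ are distinct modulo each of our primes. So each prime divides $D-(e+2\xi\ell)^2$ for at most two values of $\ell$, and at most $7$ of the $36$ numbers fail to be good. There remain at least $36-9-7=20$ primes $\ell\nmid D-e^2$ for which $-e-2\xi\ell$ is good.

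Choose such an $\ell$ among the $18$ largest primes. Then repeat the argument from $-e-2\xi\ell$, choosing $\ell'$ among the $18$ smallest. Lemmas~\ref{lm:states} and~\ref{lm:primes}, together with \eqref{eq:edge}, give
$$
F(e;s)=F(e^+;s^+),\qquad e^+=e+2\xi(\ell-\ell')>e,
$$
where $e^+$ is good and $s^+\in S$. We can make all choices so that $e^+-e$ and $s^+$ depend only on $s$ and on the residues of $e$ and $D$ modulo $\Pi$.

For each residue of $D$ we have thus defined a self-map of a finite set of pairs $(e\bmod\Pi,s)$. Every cycle of this map increases $e$ by a positive amount. Let $Q_1$ be a common multiple of $q\Pi$ and of all these amounts, including those of the mirror version. After boundedly many steps, $(e,s)$ and $(e+Q_1,s)$ reach points $(e_1,s_1)$ and $(e_1+Q_1,s_1)$ that lie over a cycle. The first of these reaches the second after boundedly many further steps.
\end{proof}

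\subsection{The state does not matter}
We will need auxiliary primes. Let $e$ be any integer, and let $J$ be a nonzero integer with $|J|\leq D^3$. For large $D$ there is a prime $\ell\in\mathcal P$ such that
\begin{equation}\label{eq:aux}
5<\ell\leq D^{1/4},\qquad\ell\nmid J,\qquad-e-2\xi\ell\ \text{ is good.}
\end{equation}
Indeed, the last condition holds on a reduced residue class modulo $\Pi$, and $\Pi$ is coprime to the modulus of $\mathcal P$. The integer $J$ has $O(\log D)$ prime factors, so the prime number theorem for a fixed modulus provides $\ell$.

\begin{Lemma}\label{lm:const}
If $e$ is good and $|e|\leq\sqrt D/4$, then $F(e;s)$ does not depend on $s\in S$. The same holds for $F^*$.
\end{Lemma}
\begin{proof}
Take $\ell$ as in \eqref{eq:aux} with $J=DQ_1$, and let $s,s'\in S$. The equation
$$
y_{s'}(e_1^2-D)=y_s(e_2^2-D)
$$
has a solution over $\mathbb F_\ell$ in which both sides are nonzero. This is clear if $y_s\equiv y_{s'}$. Otherwise the equation defines a smooth conic with at least $\ell-1$ affine points, and at most four of them have $e_1^2=D$.

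Since $\ell\nmid Q_1$, we can lift $e_1,e_2$ to integers in $[e,e+\ell Q_1]$ that are congruent to $e$ modulo $Q_1$. Choose $u\equiv u^0\bmod q$ with $4y_su\equiv e_1^2-D\bmod\ell$. Then also $4y_{s'}u\equiv e_2^2-D\bmod\ell$. By Lemmas~\ref{lm:states}--\ref{lm:period} and \eqref{eq:edge},
$$
F(e;s)=F(e_1;\xi\ell,y_s)=F^*(-e_1-2\xi\ell;\xi\ell,u)=F^*(-e-2\xi\ell;\xi\ell,u).
$$
The same computation with $s'$ and $e_2$ gives the same right-hand side.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:connect}}
\begin{proof}
We have $[v]=F(e;s)$ and $[\tilde v]=F(\tilde e;\tilde s)$ for some $s,\tilde s\in S$. Take $\ell$ as in \eqref{eq:aux} with $J=(D-e^2)(D-\tilde e^2)$. By Lemma~\ref{lm:primes} and \eqref{eq:edge}, the two classes are values of $F^*$ at $-e-2\xi\ell$ and at $-\tilde e-2\xi\ell$. These integers are good and congruent modulo $Q_1$. Lemmas~\ref{lm:period} and~\ref{lm:const} show that the two values agree.
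\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{MThm:A}}
\begin{proof}
Take $Q=Q_1$.

\medskip
\noindent{\em Injectivity.} Let $\eps$ be given by Proposition~\ref{prop:gcd}. Let $\hat\Mm$ be the connected cover of $\Mm$ defined by the kernel of the monodromy on $\V/Q\V$. Consider the staircases with $|e|,x<\eps\Aa$, together with their small deformations along $\Kc\otimes\C$. They form an open set, which our marking lifts to an open set $\Omega\subset\hat\Mm$.

Suppose that two components of $\Mm_D$ have the same invariant. By Lemma~\ref{lm:val}, it is represented by some $v^0\in\V_D$ with $x^0y^0u^0\neq0$ and $(x^0y^0u^0)_m\mid r$. Each component has a lift to $\hat\Mm$ on which $v\equiv v^0\bmod Q\V$. For large $D$, both lifts meet $\Omega$ by Lemma~\ref{lm:dense}. So the components are $[v]$ and $[\tilde v]$, where $v$ and $\tilde v$ are congruent to $v^0$ modulo $Q$ and satisfy the hypotheses of Proposition~\ref{prop:gcd}. The vectors $v^\sharp$ and $\tilde v^\sharp$ are congruent to $v^0$ modulo $q$, and to each other modulo $Q$. By Proposition~\ref{prop:connect}, the two components coincide.

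\medskip
\noindent{\em Surjectivity and periodicity.} Let $r'$ be given by Lemma~\ref{lm:val} for $P=x$, with $Q$ in place of $m$. Put $Q'=4mQr'$. Let $v^0\in\V$ be any primitive vector, translated by $G$ so that $x^0\ne0$ and $(x^0)_Q\mid r'$. Let $D\equiv\disc(v^0)\bmod Q'$.

Choose $e,x,y$, congruent to $e^0,x^0,y^0$ modulo $Q'$ and bounded in terms of $Q'$, such that $x>0$ and all prime factors of $\gcd(x,y)$ divide $Q$. As in \eqref{eq:u}, choose $u\equiv u^0\bmod Q'$ with $yu\equiv-n(e)\bmod x/x_Q$. Then $z=(n(e)+yu)/x$ is an integer congruent to $z^0$ modulo $mQ$. The resulting vector $v$ has discriminant $D$ and lies in $v^0+Q\V$. It is primitive in $\V$: at the primes dividing $Q$ this follows from the congruence, and at the others from the condition on $\gcd(x,y)$.

If $D$ is large in terms of $Q'$, then $v$ is thin. So $[v]$ is a component of $\Mm_D$ whose invariant is the orbit of $v^0$. This proves surjectivity. It also shows that the image of $\V_D$ in $\V/Q\V$ depends only on $D\bmod Q'$ for large $D$.
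\end{proof}

\subsection{Proof of Theorem~\ref{MThm:B}}
\begin{proof}
Let $\Mm^1,\dots,\Mm^n$ be the rank two orbit closures of Theorem~\ref{thm:EFW} that lie in the stratum. Let $\mathcal W$ have rank one, degree two and codimension two in $\Mm=\Mm^j$. Its tangent space contains $\Kc$. The plane spanned by $\re\omega$ and $\im\omega$ is defined over a real quadratic field. It is orthogonal to its Galois conjugate, and together they span $p(T)$ \cite{Wri14,Fil16}. So $v_\phi$ is proportional to a rational vector, and $\mathcal W$ is the image of a component of some $\Mm_D$. Here $D$ is not a square and $\phi$ is injective on $H$. Hence $D$ is the discriminant of $\mathcal W$. Conversely, every component of $\Mm_D$ with $D$ non-square gives such an orbit closure.

If two distinct components have the same image, they lie over the locus where two branches of $\bigcup\Mm^j$ of the same dimension meet. By Lemma~\ref{lm:dense}, this happens only finitely often. So for large non-square $D$,
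$$
N(D)=\sum_j\#\pi_0(\Mm^j_D),\qquad N_0(D)=\sum_{\dim\Mm^j=4}\#\pi_0(\Mm^j_D).
$$
By Theorem~\ref{MThm:A}, these sums are periodic for large $D$. Each remaining value is finite by Lemma~\ref{lm:dense}, since $\Mm^j_D$ is a proper closed subset of $\Mm^j$.
\end{proof}

\subsection{Proof of Theorem~\ref{MThm:C}}
\begin{proof}
M\"oller \cite{Mol} showed that Teichm\"uller curves are defined over $\overline\Q$, and that the absolute Galois group permutes them together with their lines of generating differentials. Let $A$ be the smallest quotient of the Jacobian, with connected kernel, from which $\omega$ is pulled back. The dimension of $A$ is the degree of the closed orbit. In degree two, the order defining the discriminant is the order of real multiplication on $A$. So Galois conjugation preserves the stratum, the degree and the discriminant.

There are finitely many curves of degree at least three in genus $g$, by Theorem~\ref{thm:EFW}. In degree two, Theorem~\ref{MThm:B} bounds the number of curves of each discriminant. The Galois orbits therefore have bounded size.
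\end{proof}

\end{document}
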